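\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Proj}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\bm}{\mathbf m}
\renewcommand{\O}{\mathcal O}
\def\geq{\geqslant}
\def\leq{\leqslant}

\begin{document}

\title[Surfaces with prescribed singularities]{The Mori cone of a very general surface with prescribed singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix finitely many isolated surface singularities in $\Proj^3$ and a resolution of each. We prove that, on the resolution of a very general surface of large degree with these singularities, every irreducible curve which is not exceptional has positive self--intersection. This determines the whole Mori cone, and shows that no nef ray of square zero is effective.
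\end{abstract}

\maketitle

\section*{Introduction}

Let $X_n$ be the blow--up of the complex plane at $n$ very general points. In \cite{CM}, Ciliberto and Miranda found nef classes of square zero on $X_n$ with no effective multiple. These support an expected picture (see \cite{CHMR,dF}): the only negative curves on $X_n$ should be the unavoidable ones, and the rest of the Mori cone should be governed by the intersection form. One can ask the same of any family of surfaces. If some negative curves are prescribed and the surface is otherwise general, are there any others? We answer this for the exceptional curves of arbitrary isolated hypersurface singularities, on surfaces of large degree.

Fix distinct points $o_1,\ldots,o_r\in\C^3\subset\Proj^3$, with maximal ideals $\m_j$. At each $o_j$ fix a germ of surface $f_j=0$ with at most an isolated singularity, and a resolution of it, not necessarily minimal. Let $Z$ be the finite scheme defined by the ideals $(f_j)+\m_j^\nu$, with $\nu$ fixed and large. A general surface $S$ of large degree containing $Z$ has the given germs at the $o_j$ and is smooth elsewhere (see \S\ref{sec:main}). Let $\tilde S\to S$ be the prescribed resolution, $\Gamma_1,\ldots,\Gamma_s$ its exceptional curves and $H$ the pull back of the hyperplane class. Let $\mathcal Q$ be the cone of real classes $\xi$ with $\xi^2\geq0$ and $\xi\cdot H\geq0$.

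\begin{theorem}\label{thm:main}
There is a $d_0$ such that, for all $d\geq d_0$ and for a very general surface $S$ of degree $d$ containing $Z$:
\begin{enumerate}
\item[(a)] every irreducible curve on $\tilde S$ other than $\Gamma_1,\ldots,\Gamma_s$ has positive self--intersection;
\item[(b)] the Mori cone of $\tilde S$ is $\mathcal Q+\R_{\geq0}\Gamma_1+\cdots+\R_{\geq0}\Gamma_s$, and the nef cone consists of the $\xi\in\mathcal Q$ with $\xi\cdot\Gamma_i\geq0$ for all $i$;
\item[(c)] no non--zero nef class of square zero on $\tilde S$ has an effective multiple.
\end{enumerate}
\end{theorem}

The curves $\Gamma_i$ may have high genus, and their dual graph may contain cycles. The germs may also be smooth, so the theorem covers every cluster of proper or infinitely near points, however special. In the language of \cite{CHMR}, each ray in (c) is \emph{good} if rational and \emph{wonderful} if irrational. Some bound on $d$ is needed, since a surface of degree $d$ with a point of multiplicity $d-1$ contains lines through that point. The theorem says nothing about $d=1$, and the $(-1)$--curves conjecture for $X_n$ is not settled here.

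As for earlier work, quadric cones over $8$--dimensional spheres in the boundary of the Mori cone of $X_n$ were found in \cite{CMR}. Recently OpenAI proved Nagata's conjecture \cite{O1}, as well as the maximality of the Seshadri constant of an ample line bundle $L$ on a surface at sufficiently many very general points \cite{O2}; see \cite{Br,I,LU,T} for accounts and explicit bounds. The closest result to ours is due to Cao \cite{Ca}, following Rollenske \cite{Ro}: on a very general smooth surface of degree $d\geq4$, the class $H$ has maximal Seshadri constant at any number of very general points.

Each of these maximality statements produces one boundary ray. To obtain a whole cone we must let $L$ vary. The number of points required in \cite{O2,Br,I,LU} depends on a very ample multiple of $L$, so it is unbounded on every open set of classes. We need a bound which is uniform, up to the walls of the nef cone.

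\begin{theorem}\label{thm:uniform}
Let $\pi\colon X\to X_0$ be a resolution of a normal projective surface, with exceptional curves $\Gamma_1,\ldots,\Gamma_s$, and let $A$ be the pull back of an ample divisor. There are $\epsilon>0$ and $N_0$ with the following property. Let $L=A-\Gamma$, where $\Gamma$ is a rational combination of the $\Gamma_i$ with $-\Gamma^2\leq\epsilon$ and $L\cdot\Gamma_i\geq0$ for all $i$. Let $N,N'\geq N_0$ be integers and $m,m'>0$ real numbers with
$$Nm^2+N'm'^2=L^2,\qquad Nm^2\geq L^2/4,\qquad N'm'^2\geq L^2/4.$$
Blow up $N+N'$ very general points of $X$, and let $E$ and $E'$ be the sums of the first $N$ and of the last $N'$ exceptional curves. Then $L-mE-m'E'$ is nef. If $16$ divides $N$ and $N'$, no positive multiple of it is linearly equivalent to an effective divisor.
\end{theorem}

In \S\ref{sec:deg} we recall the degenerations which reduce interpolation problems to polygons. In \S\ref{sec:poly} we find a dissection which handles polygons with arbitrarily short sides by means of a fixed number of points. Such sides appear when $L$ approaches a wall, and this is the main step towards Theorem \ref{thm:uniform}, which is proved in \S\ref{sec:uniform}.

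Theorem \ref{thm:main} is proved in \S\ref{sec:main}. We start from any surface with the given singularities, whose negative curves we do not know. We blow up many points, and map the result to $\Proj^3$ by a linear system whose square is very small compared with what it was before the points were imposed. The image is a specialization of $S$, on which all the classes to be tested fall in the range of Theorem \ref{thm:uniform}. The idea of specializing a hypersurface to a projection goes back at least to Koll\'ar \cite{K}.

\section{The degeneration method}\label{sec:deg}

Let $V$ be a finite dimensional space of holomorphic functions, or of sections of a line bundle, on a connected complex surface $U$. We say that $\bm=(m_1,\ldots,m_n)$ \emph{exhausts} $V$ if there are distinct points $p_1,\ldots,p_n\in U$ such that no non--zero element of $V$ has multiplicity at least $m_i$ at every $p_i$. The same then holds for a dense open set of $n$--tuples, so we may shrink $U$ freely. Repeated multiplicities are written as exponents.

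For a bounded set $P\subset\R^2$, let $V(P)$ be the space of Laurent polynomials in $x,y$ with exponents in $P$, viewed on the torus $(\C^*)^2$. We write $|P|$ for the area of $P$.

We say that $V$ \emph{degenerates into} $V(P)$ if, after a sequence of changes of coordinates whose domains exhaust the torus, suitable bases of $V$ converge uniformly on compact sets to linearly independent elements of $V(P)$. In this case whatever exhausts $V(P)$ also exhausts $V$, because the injectivity of a jet map is an open condition.

The basic example is the substitution $(x,y)\mapsto(t^{\omega_1}x,t^{\omega_2}y)$ with $t\to0^+$. It degenerates $V$ into the span of the initial forms of its elements, that is, of their parts of least weight. Here $\omega\in\R^2$ is arbitrary for Laurent polynomials, and has positive entries for convergent power series.

Part (a) of the next lemma is the compression used in \cite{O2,I}, part (b) is Dumnicki's cutting method \cite{Du}, and part (c) is a standard collision argument (cf.\ \cite{CMR}).

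\begin{lemma}\label{lem:moves}
Let $P$ be a convex polygon.
\begin{enumerate}
\item[(a)] Let $P'$ be obtained by sliding each vertical chord of $P$ until its lower end lies on the horizontal axis. Then $V(P)$ degenerates into $V(P')$.
\item[(b)] Let a line cut $P$ into closed polygons $P_1,P_2$. If $\bm_i$ exhausts $V(P_i)$ for $i=1,2$, then $(\bm_1,\bm_2)$ exhausts $V(P)$.
\item[(c)] Let $M\geq1$ be an integer. If $(4M+1,\bm)$ exhausts a space $V$, so does $(M^{16},\bm)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A column of $n$ lattice points of $P$ contributes the span of $x^ay^b(y-1)^i$, with $0\leq i<n$, for some $a,b$. Substitute $y=1+ty'$, divide by $t^i$ and let $t\to0$.

(b) Choose points at which $\bm_2$ exhausts $V(P_2)$, and let $W\subset V(P)$ be the subspace satisfying these conditions. Every non--zero element of $W$ has an exponent outside $P_2$. Hence, for a suitable weight normal to the line, its initial form lies in $V(P_1)$. Thus $\bm_1$ exhausts $W$.

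(c) Choose points at which $(4M+1,\bm)$ exhausts $V$, and let $W$ be the subspace satisfying the conditions $\bm$. Taking tangent cones at the first point, $W$ degenerates into the polynomials of degree at most $4M$. These are exhausted by $(M^{16})$, by Nagata's theorem \cite{N}.
\end{proof}

The last degeneration introduces a real parameter. The use of a node for this purpose is the key idea of \cite{O1,O2}. The version below, in which the node is smoothed, is closest to \cite{Br}.

Let $Q$ be the triangle with vertices $(1,0),(0,1),(-1,-1)$. For a convex polygon $P$ and a real $j\geq0$, set $P_j=\{u: u+jQ\subset P\}$. This is non--empty for $j$ in an interval $[0,h]$. Let $\lambda(j)$ be the mixed area of $P_j$ and $Q$, normalized so that the mixed area of $Q$ with itself is $2|Q|=3$. As $j$ grows, each side of $P_j$ moves inwards at a speed given by the support function of $Q$. Therefore $\lambda(j)=-\frac{d}{dj}|P_j|$. For $0<\theta<1$ the region
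$$P^\theta=\{(i,j):\ 0\leq j\leq h,\ \ -\theta\lambda(j)\leq i\leq(1-\theta)\lambda(j)\}$$
thus has the same area as $P$.

\begin{proposition}\label{prop:shear}
$V(P)$ degenerates into $V(P^\theta)$.
\end{proposition}

\begin{proof}
The Laurent polynomial $G=x+y+x^{-1}y^{-1}-3$ is irreducible and has Newton polygon $Q$. Near $(1,1)$ there are local coordinates $\xi,\eta$ with $G=\xi\eta$. For an integer $j\geq0$, the multiples of $G^j$ in $V(P)$ form the space $G^jV(P_j)$. Choose a complement $U_j$ of $GV(P_{j+1})$ in $V(P_j)$. Since $G-t$ also has Newton polygon $Q$, we have
$$V(P)=\bigoplus_j\,(G-t)^jU_j$$
for $t=0$, hence for all small $t$.

Fix $j$, write $\lambda=\lambda(j)$, and let $F=\sum c_{pq}\xi^p\eta^q$ be a non--zero element of $U_j$. By Bernstein's theorem \cite{Be}, the isolated common zeros of two Laurent polynomials, counted with multiplicity, number at most the mixed area of their Newton polygons. As $G$ does not divide $F$, the orders of $F(\xi,0)$ and $F(0,\eta)$ add up to at most $\lambda$. Hence
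$$\|F\|=\max\{|c_{p0}|,\,|c_{0q}|:\ p\leq(1-\theta)\lambda,\ q\leq\theta\lambda\}$$
is a norm on $U_j$.

Take $K>\lambda(0)+1$ and introduce coordinates $z,w$ by
$$\xi=t^\theta z,\qquad \eta=t^{1-\theta}z^{-1}(1+t^{K-1}w),$$
so that $G-t=t^Kw$. For $p,q\geq0$, the coefficients of $z^p$ and $z^{-q}$ in $F(t^\theta z,t^{1-\theta}z^{-1})$ are
$$t^{\theta p}\bigl(c_{p0}+O(t)\|F\|\bigr)\qquad\text{and}\qquad t^{(1-\theta)q}\bigl(c_{0q}+O(t)\|F\|\bigr).$$
Let $R_tF$ be the part of this Laurent series with exponents in $[-\theta\lambda,(1-\theta)\lambda]$, and set $\rho=t^{\theta(1-\theta)\lambda}$. For small $t$, some coefficient of $R_tF$ has modulus at least $\rho\|F\|/2$. On the other hand $F(\xi,\eta)-R_tF=o(\rho)\|F\|$, uniformly for $(z,w)$ in a compact subset of the torus.

So $R_t$ is injective. Choose a basis of $U_j$ whose image under $R_t$ is orthonormal with respect to the monomial basis. Along a sequence $t\to0$, its elements converge to orthonormal Laurent polynomials in $z$ with exponents in $[-\theta\lambda,(1-\theta)\lambda]$. Multiplying them by $t^{-Kj}(G-t)^j=w^j$, and letting $j$ vary, gives the required bases of $V(P)$.
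\end{proof}

\section{Perfect polygons}\label{sec:poly}

Fix a real number $m>0$. We call a convex polygon $P$ \emph{$m$--integral} if $N=2|P|/m^2$ is an integer. We call it \emph{$m$--perfect} if moreover $(M^N)$ exhausts $V(kP+u)$ for all real $k>0$, all $u\in\R^2$ and all integers $M>km$.

This property is invariant under translations and under $\mathrm{GL}_2(\Z)$. By \S\ref{sec:deg}, $P$ is $m$--perfect if $P'$ or some $P^\theta$ is, or if a line cuts it into two $m$--perfect polygons.

A trapezoid of height $l$ with horizontal bases is \emph{flat} if, for some $\sigma$, its other two sides satisfy $|dx/dy|\leq\sigma$ and both bases have length at least $(1+\sigma)l$. Part (a) below is essentially the argument of \cite{O2}, as presented in \cite{I,LU}.

\begin{lemma}\label{lem:tiles}
An $m$--integral convex polygon $P$ is $m$--perfect in the following cases:
\begin{enumerate}
\item[(a)] $P$ is a triangle containing a translate of $mQ$;
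\item[(b)] $P$ is a quadrilateral with a vertical diagonal, and both the length of this diagonal and the horizontal width of $P$ are at least $4m$;
\item[(c)] $P$ is a flat trapezoid of height $l\geq8m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) First let $T$ be a triangle of horizontal width $Nm$ whose longest vertical chord has length $m$. We claim that it is $m$--perfect. Suppose that $0\neq F\in V(kT+u)$ has multiplicity at least $M>km$ at $N$ distinct points of the curve $y=1$. Write $F=(y-1)^jF_1$ with $F_1(x,1)\neq0$. Each column occurring in $F$ lies on a chord of length at least $j$. So $j\leq km$, and the exponents of $F_1(x,1)$ lie in an interval of length $N(km-j)$. But $F_1(x,1)$ has at least $N(M-j)$ roots in $\C^*$, a contradiction.

Now let $P$ be as in (a), and use the notation preceding Proposition \ref{prop:shear}. Then $h\geq m$, and $P_j$ is homothetic to $P$ with ratio $1-j/h$. Hence $\lambda(j)=\tau(h-j)$, with $\tau=2|P|/h^2\geq3$. So $P^\theta$ is a triangle with base $\tau h$ and height $h$. After the shear $(x,y)\mapsto(x+py,y)$, with $p\in\Z$, its apex lies at horizontal distance $(p+\theta\tau)h$ to the right of the left end of the base. Choose $p$ and $\theta$ so that this distance is $Nm$. Since $Nm=\tau h^2/m\geq\tau h$, we get a triangle of width $Nm$ and area $Nm^2/2$, to which the claim applies.

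(b) Here $P'$ is a triangle whose base and height are at least $4m$, with the apex above the base. It contains a square of side $2m$ with horizontal base, hence a translate of $mQ$.

(c) By flatness, $h=l/2$, and for $0\leq j<h$ no side of $P_j$ disappears. So $\lambda$ is affine and $P^\theta$ is a trapezoid of height $h$. One of its diagonals has horizontal extent $\theta\lambda(0)+(1-\theta)\lambda(h)$. From $P_h+hQ\subset P$ we get $\lambda(0)\geq\lambda(h)+3h$, so we can choose $\theta$ making this extent an integer multiple of $h$. An integral shear then makes the diagonal vertical, of length $h\geq4m$. The width becomes $\lambda(0)+\lambda(h)\geq3h$, and (b) applies.
\end{proof}

In the next statement there is no lower bound on the lengths of the sides. Each short side will be absorbed by a large quadrilateral, and trapezoids will provide the freedom needed to make all the pieces $m$--integral.

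\begin{proposition}\label{prop:slab}
For all integers $n\geq0$ and $\sigma\geq1$ there is a number $\delta=\delta(n,\sigma)$, with $0<\delta\leq1/(8\sigma)$, having the following property. Let
$$\Pi=\{(x,y):\ 0\leq y\leq h,\ \ \mu(y)\leq x\leq\ell(y)\},$$
where $\mu$ is affine, $\ell$ is concave and piecewise affine, and all their slopes lie in $[-\sigma,\sigma]$. Suppose that $\ell$ has at most $n$ break points, all in $(0,\delta h]$, that $\ell(0)-\mu(0)\geq h/\delta$, and that $m\leq\delta h$. If $\Pi$ is $m$--integral, it is $m$--perfect.
\end{proposition}

\begin{proof}
If $\ell$ is affine and $\delta\leq1/(8\sigma)$, Lemma \ref{lem:tiles}(c) applies. This settles $n=0$. For $n>0$ we argue by induction, setting $\delta'=\delta(n-1,2\sigma)$ and $\delta=\delta'/4\leq1/(64\sigma)$. We may assume that $\ell$ is not affine.

Let $a$ be the last break point, let $p_1=(\ell(a),a)$, and let $p_0$ be the vertex preceding $p_1$ on the right hand boundary of $\Pi$. For $h'\in[h/2,3h/4]$ put
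$$p_2=(\ell(h'),h'),\qquad p_3=(\ell(a)-2\sigma(h'-a),\,h').$$
The line $p_0p_3$ cuts the convex quadrilateral $R=p_0p_1p_2p_3$ off $\Pi\cap\{y\leq h'\}$. The function $\phi=x+2\sigma y$ is constant on the diagonal $p_1p_3$. Along the right hand boundary it increases at rate at least $\sigma$. Therefore
$$|R|=\tfrac12(h'-a)\bigl(\phi(p_2)-\phi(p_0)\bigr)$$
varies by at least $h^2/16$ as $h'$ varies, and we can fix $h'$ so that $R$ is $m$--integral. In the coordinates $(\phi,y)$ the diagonal $p_1p_3$ is vertical. Its length and the width of $R$ are at least $h/4$, so $R$ is $m$--perfect by Lemma \ref{lem:tiles}(b).

Next let
$$\mu_1(y)=\mu(y)+\tfrac12\bigl(\ell(0)-\mu(0)\bigr)+\kappa(y),$$
where $\kappa$ is a small affine function to be chosen. Cut $\Pi$ along $x=\mu_1(y)$, and call $T_1$ the trapezoid on the left. Cut the remainder along $y=h'$, and call $T_2$ the trapezoid on top. Finally cut off $R$, and call $\Pi_1$ what is left.

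Compared with $\kappa=0$, the areas of $\Pi_1$ and $T_2$ decrease by
$$h'\,\kappa(h'/2)\qquad\text{and}\qquad (h-h')\,\kappa\bigl((h+h')/2\bigr).$$
These two values of $\kappa$ can be prescribed independently. Choose them in $[0,2m^2/h]$ so that $\Pi_1$ and $T_2$ are $m$--integral. Then $T_1$ is $m$--integral as well, the slope of $\kappa$ lies in $[-1,1]$, and $|\kappa|\leq h$ on $[0,h]$.

The non--horizontal sides of $T_1$, $T_2$ and $\Pi_1$ satisfy $|dx/dy|\leq2\sigma$. The bases of $T_1$ and $T_2$ have length at least $h/(2\delta)-h-2\sigma h\geq(1+2\sigma)h$, and their heights are at least $h/4\geq8m$. So both are $m$--perfect by Lemma \ref{lem:tiles}(c). The polygon $\Pi_1$ has at most $n-1$ break points, height $h'\in[h/2,h]$, and lower base of length at least $h/(2\delta)-h\geq h'/\delta'$. Since $\delta h\leq\delta'h'$, it is $m$--perfect by induction. Undoing the three cuts, we see that $\Pi$ is $m$--perfect.
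\end{proof}

\section{The proof of the uniform bound}\label{sec:uniform}

In this section we prove Theorem \ref{thm:uniform}. Fix a smooth very ample curve $C\sim cA-D$, where $c$ is a positive integer and $D$ is an effective divisor whose support is the union of the $\Gamma_i$. Put
$$\sigma=c^2A^2,\qquad \delta=\delta(2^s,\sigma),\qquad h_0=\min\Bigl\{\frac1{64c},\frac{\delta cA^2}4\Bigr\},\qquad y_0=\delta h_0.$$
The intersection form is negative definite on the span of the $\Gamma_i$. So we can choose $\epsilon\leq A^2/2$ such that $-\Gamma^2\leq\epsilon$ implies $\Gamma\leq y_0D$.

Let $L=A-\Gamma$ be as in the statement. Since $\Gamma\cdot\Gamma_i\leq0$ for all $i$, the divisor $\Gamma$ is effective. Moreover $tA-\Gamma$ is nef for every $t\geq cy_0$. Indeed it is non--negative on the $\Gamma_i$, and on any other irreducible curve $B$ we have
$$\Gamma\cdot B\leq y_0D\cdot B\leq cy_0A\cdot B.$$
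In particular $L$ is nef, and $L^2\geq A^2/2$.

Choose local coordinates $x,y$ at a point of $C$ outside the $\Gamma_i$, with $C$ given by $y=0$. Order monomials first by the exponent of $y$ and then by that of $x$. The least exponents of the sections of $kL$ lie in $k\Delta$, where $\Delta$ is the Newton--Okounkov polygon of $L$. Using a weight $(1,\omega_2)$ with $\omega_2\gg0$, we see that $H^0(X,kL)$ degenerates into $V(k\Delta)$ whenever $kL$ is integral.

To describe $\Delta$, write
$$L-yC\sim_{\R}\bigl((1-cy)A-\Gamma\bigr)+yD=(1-cy)A+(yD-\Gamma).$$
For $0\leq y\leq y_0$ the first expression is the sum of a nef divisor and an effective exceptional one. So the negative part of $L-yC$ is supported on the $\Gamma_i$. For $y_0\leq y\leq1/c$ the second expression is the Zariski decomposition. Let $\ell(y)$ be the degree on $C$ of the positive part of $L-yC$. By \cite[Theorems A and 6.4]{LM},
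$$\Delta=\{(x,y):\ 0\leq y\leq1/c,\ \ 0\leq x\leq\ell(y)\},\qquad |\Delta|=L^2/2,$$
and $\ell$ is concave.

The positive part is the projection of $L-yC$ orthogonal to some subset of the $\Gamma_i$. Hence at each point $\ell$ agrees with one of $2^s$ affine functions. The slope of each is minus the square of the corresponding projection of $C$, and so lies in $[-\sigma,0)$. Therefore $\ell$ has at most $2^s$ break points. They all lie in $(0,y_0]$, because $\ell(y)=(1-cy)cA^2$ for $y\geq y_0$. Note also that $cA^2/2\leq\ell\leq cA^2$ on $[0,2h_0]$.

We have $m,m'\leq\sqrt{A^2/N_0}$. If $N_0$ is large, independently of $L$, then $m\leq\delta h_0$, and there is an $h\in[h_0,2h_0]$ such that $\Pi=\Delta\cap\{y\leq h\}$ is $m$--integral. By Proposition \ref{prop:slab}, $\Pi$ is $m$--perfect. Its area is at most $2h_0cA^2\leq L^2/16$.

The rest of $\Delta$ is a triangle. Cut it by a line through its apex into two triangles, of areas $Nm^2/2-|\Pi|$ and $N'm'^2/2$. Both have area at least $A^2/32$ and bounded diameter, so they contain a disc of fixed radius. By Lemma \ref{lem:tiles}(a), for $N_0$ large the first is $m$--perfect and the second is $m'$--perfect. By Lemma \ref{lem:moves}(b) we conclude that
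\begin{equation}\label{eq:exhaust}
(M^N,M'^{N'})\ \text{ exhausts }\ H^0(X,kL)\qquad\text{whenever }\ M>km,\ \ M'>km'.
\end{equation}

Take the $N+N'$ points so general that each of the countably many systems $|kL|$, with assigned multiplicities at these points, has its least possible dimension. The class $\xi=L-mE-m'E'$ has $\xi^2=0$ and $\xi\cdot A>0$, so it is pseudoeffective. If it were not nef, the positive part of its Zariski decomposition would have positive square, and $\xi$ would be big. It would remain big after slightly increasing $m$ and $m'$ to rational numbers, contradicting \eqref{eq:exhaust}. Hence $\xi$ is nef.

Finally suppose that $16$ divides $N$ and $N'$, and that $k\xi$ is integral. After multiplying $N_0$ by $16$, we may apply \eqref{eq:exhaust} to the data $N/16$, $N'/16$, $4m$, $4m'$. Thus
$$\bigl((4km+1)^{N/16},\,(4km'+1)^{N'/16}\bigr)$$
exhausts $H^0(X,kL)$. By repeated use of Lemma \ref{lem:moves}(c), so does $((km)^N,(km')^{N'})$. This proves Theorem \ref{thm:uniform}.

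\section{The proof of the main theorem}\label{sec:main}

\subsection*{The family of resolutions}
The given resolutions are induced by blowing up an ideal $\bb\subset\O_{\Proj^3}$ cosupported in $\{o_1,\ldots,o_r\}$. Let $J_j$ be the Jacobian ideal of $f_j$. Choose $n\geq2$ with $\m_j^n\subset\m_j\bb$ at each $o_j$. We take $\nu\geq n$ so large that $\m_j^\nu\subset\m_j^nJ_j^2$ and $f_j\notin\m_j^\nu$. Call a surface \emph{admissible} if at each $o_j$ it has a local equation $f_j+g_j$ with $g_j\in\m_j^\nu$. For large $d$, the admissible surfaces form a dense open subset $T_d$ of the linear system of surfaces of degree $d$ containing $Z$. By Bertini's theorem, the general one is smooth away from the $o_j$.

By Tougeron's implicit function theorem \cite{To}, if $g_j\in\m_j^nJ_j^2$ then $f_j+g_j=f_j\circ\psi$, for a local automorphism $\psi$ congruent to the identity modulo $\m_j^n$. Locally in families, $\psi$ can be chosen to depend holomorphically on the parameters. Such a $\psi$ preserves $\bb$ and acts trivially on $\bb/\m_j\bb$, hence on the fibre over $o_j$ of the blow--up of $\bb$.

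So, blowing up $\bb$ on the universal surface, we get a flat projective family over $T_d$ with fibres $\tilde S$. Near the exceptional curves it is locally a product with the given resolutions, and each $\Gamma_i$ extends to a Cartier divisor $\Gamma_i\times T_d$.

We use the following case of the Noether--Lefschetz theorem with base locus of Brevik and Nollet \cite{BN}: if $Z\subset\Proj^3$ is a finite scheme and $d\gg0$, the divisor class group of a very general surface of degree $d$ containing $Z$ is generated by the hyperplane class. Hence, for very general $S\in T_d$, the group $\mathrm{Pic}(\tilde S)$ is generated by $H$ and the $\Gamma_i$. By semicontinuity, a class which is effective on such an $\tilde S$ has a non--zero section on every fibre of the family.

\subsection*{A special fibre}
It suffices to treat large $d$ in a fixed residue class modulo $16$. Fix an admissible surface $X_0$, smooth away from the $o_j$, of degree $e\equiv d\pmod{16}$. Let $\pi\colon X\to X_0$ be its prescribed resolution and $A$ the hyperplane class. Let $\epsilon\leq e/2$ and $C\sim cA-D$ be as in \S\ref{sec:uniform}.

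Fix an integer $q$ so large that $\pi_*\O_X(-qD)\subset\m_j^\nu\O_{X_0}$ for all $j$, and that $(q-3)C-K_X$ is ample. (We may discard the points $o_j$ over which $\pi$ is an isomorphism, or blow them up once, so we assume that there are none.) Fix also an integer $b\geq10$ with
$$(1+2/b)^2(e-\epsilon/2)<e.$$

Now let $d\to\infty$. Choose integers $a\equiv1\pmod{16}$ such that $d/a^2\to\epsilon/2$. Since $b^2$ and $(b+1)^2$ are coprime, we can write
\begin{equation}\label{eq:degree}
a^2e-d=Nb^2+N'(b+1)^2,
\end{equation}
with $N,N'$ positive multiples of $16$ and $N-N'$ bounded. For large $d$ we have $N,N'\geq N_0$, and the ratios $N/N'$ and $Nb^2/(N'(b+1)^2)$ lie in $[1/3,3]$. By the choice of $b$ we also have
\begin{equation}\label{eq:room}
(N+N')(b+2)^2\leq(a-qc)^2e.
\end{equation}

Let $Y$ be the blow--up of $X$ at $N+N'$ very general points, with $E,E'$ as in Theorem \ref{thm:uniform}, and set
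$$H_Y=aA-bE-(b+1)E'.$$
By \eqref{eq:degree}, $H_Y^2=d$.

\begin{lemma}\label{lem:projection}
For large $d$ there are an integral surface $S_0\in T_d$ and a birational morphism $Y\to\tilde S_0$ which pulls $H$ back to $H_Y$ and each $\Gamma_i$ back to $\Gamma_i$.
\end{lemma}

\begin{proof}
Write $H_Y-qD\sim K_Y+M$, where
$$M=(qC-K_X)+\bigl((a-qc)A-(b+1)E-(b+2)E'\bigr).$$
By Theorem \ref{thm:uniform} with $\Gamma=0$ and $m=m'$, the class $A-\sqrt{e/(N+N')}\,(E+E')$ is nef. It remains nef if its multiplicities are lowered and stay non--negative. So, by \eqref{eq:room}, the second summand of $M$ is nef. It follows that $M$ has degree at least $3$ on every curve, and that $M^2\geq9$.

By Kodaira vanishing, $H^1(Y,H_Y-qD)=0$. Moreover $|H_Y-qD|$ has no base points: by Reider's theorem \cite{Re}, for $M$ nef with $M^2\geq5$, a base point of $|K_Y+M|$ lies on a curve of $M$--degree at most $1$.

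Near $\pi^{-1}(o_j)$ the bundle $\O_Y(H_Y)$ is trivial. Let $x_1,x_2,x_3$ be the affine coordinates of $\C^3$. By the vanishing, there are sections $s_0,\ldots,s_3$ of $H_Y$ which agree there with $1,x_1,x_2,x_3$ modulo $\O_Y(-qD)$. Add to each of them a general element of $H^0(Y,H_Y-qD)$. Since this system has no base points and $Y$ is a surface, for each $j$ the three sections $s_i-x_i(o_j)s_0$ then have no common zero outside $\pi^{-1}(o_j)$.

Hence $(s_0:\cdots:s_3)$ is a morphism $\varphi\colon Y\to\Proj^3$ with $\varphi^{-1}(o_j)=\pi^{-1}(o_j)$ as sets. By the choice of $q$, near this set $\varphi=\psi_j\circ\pi$, where $\psi_j$ is a local automorphism of $\C^3$ congruent to the identity modulo $\m_j^\nu$. So $\varphi$ is birational onto its image $S_0$, which has degree $H_Y^2=d$. The germ of $S_0$ at $o_j$ is $\psi_j(X_0)$, so $S_0$ is admissible. Finally, $\psi_j$ preserves $\bb$ and acts trivially on the exceptional fibre, so $\varphi$ lifts to $\tilde S_0$ as required.
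\end{proof}

\subsection*{Conclusion}
Let $S\in T_d$ be very general. Suppose that $B\subset\tilde S$ is an irreducible curve, different from the $\Gamma_i$, with $B^2\leq0$. Then $B\sim kH-F$, where $k\geq1$ and $F$ is a combination of the $\Gamma_i$. Since $B\cdot\Gamma_i\geq0$ for all $i$, the divisor $F$ is effective. Also $-F^2\geq k^2d$. By semicontinuity and Lemma \ref{lem:projection}, the class $kH_Y-F$ is effective on $Y$.

As $d/a^2<\epsilon$, there is a rational $t\in(0,1]$ such that $\Gamma=tF/(ka)$ satisfies
$$d/a^2\leq-\Gamma^2\leq\epsilon.$$
Then $L=A-\Gamma$ satisfies the hypotheses of Theorem \ref{thm:uniform}, and the class
$$\zeta=\frac{kH_Y-tF}{ka}=L-\frac baE-\frac{b+1}aE'$$
has an effective multiple. By \eqref{eq:degree},
$$L^2\leq e-\frac d{a^2}=N\frac{b^2}{a^2}+N'\frac{(b+1)^2}{a^2}.$$
Choose $u\in(0,1]$ such that $m=ub/a$ and $m'=u(b+1)/a$ satisfy $Nm^2+N'm'^2=L^2$. By Theorem \ref{thm:uniform}, the class $\xi=L-mE-m'E'$ is nef and has no effective multiple. If $u=1$ then $\xi=\zeta$, a contradiction. If $u<1$ then
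$$\xi\cdot\zeta=(1-1/u)L^2<0,$$
again a contradiction. This proves (a).

By (a), every irreducible curve on $\tilde S$ is one of the $\Gamma_i$ or has class in $\mathcal Q$. By Riemann--Roch, $\mathcal Q$ is contained in the Mori cone. This gives the first assertion of (b), and the second follows by duality.

For (c), suppose that a non--zero nef class $\xi$ with $\xi^2=0$ is represented by an effective real divisor. Its components are orthogonal to $\xi$, so they have non--positive square by the Hodge index theorem. By (a) they are among the $\Gamma_i$, whence $\xi^2<0$. This contradiction completes the proof of Theorem \ref{thm:main}.

\end{document}
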